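\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defs}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfg}{\mathbf{g}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmD}{\mathrm{D}}
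\newcommand{\ad}{\mathrm{ad}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\numberwithin{equation}{section}

\title[A minimax gap for statistical solutions]{A minimax gap between Foias-Prodi and Vishik-Fursikov statistical solutions of the forced Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q30, 76D05, 76D06}
\keywords{Navier-Stokes equations, statistical solutions, auxiliary functionals, minimax theorem, Leray-Hopf solutions, energy equality}

\begin{abstract}
  An ensemble of turbulent flows can be described by measures on the phase space that obey the Liouville equation and a mean energy inequality, following Foias and Prodi, or by a measure on individual Leray-Hopf solutions, following Vishik and Fursikov. The second description always yields the first, and the converse has been an open question. We show that the converse is false for the three-dimensional Navier-Stokes equations with a time-dependent force in $L^q(0,T;L^2)$, for some $q>1$. In terms of the minimax principle for auxiliary functionals, an infimum and a maximum fail to commute. We prove this by constructing two weak solutions with the same force, one of which loses energy at the instant when the other gains it. In particular, we obtain a Leray-Hopf solution that violates the energy equality with a force in the energy class $L^1(0,T;L^2)$. Forces that are bounded in time are not covered.
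\end{abstract}

\maketitle

\section{Introduction}

This article compares the two classical notions of statistical solution of the three-dimensional incompressible Navier-Stokes equations. We show that they differ, for forces in the class in which Leray-Hopf solutions are usually constructed, and that the Leray-Hopf solutions themselves may lose energy.

The first notion is due to Foias and Prodi \cite{Foias72, FoiasProdi76}; see also \cite{FMRT}. It is a family of probability measures $\mu_t$ on the phase space that satisfies the Liouville equation and a strengthened mean energy inequality. The second goes back to Vishik and Fursikov \cite{VF} and starts from a measure on trajectories. In the form given by Foias, Rosa and Temam \cite{FRT13}, this measure is carried by Leray-Hopf solutions, and its time marginals form a Foias-Prodi solution. Several properties of statistical solutions are known only for such marginals, and it was left open whether there are any other Foias-Prodi solutions \cite{FRT13, FRT19}. In other words, one asks whether an energy inequality in the mean can always be traced back to an energy inequality for the members of an ensemble.

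Our result can be restated in terms of the theory of optimal bounds. Tobasco, Goluskin and Doering \cite{TGD} used Sion's theorem to write the largest time average of an observable, for an ordinary differential equation, as an infimum over auxiliary functions of a pointwise maximum. Rosa and Temam \cite{RT} carried this to infinite dimensions, treating the constraints that define a statistical solution as dual to auxiliary functionals. In Theorem \ref{thmminimax} we apply their argument on a space of trajectories, with the energy inequality as the constraint. Each auxiliary functional $\Psi$ of the energy has a defect $\Dcal_\Psi(\bfu)$ along a weak solution $\bfu$. For an observable $\phi$ on a compact family of weak solutions, the largest value of $\phi$ on the Leray-Hopf members and its largest mean over the Foias-Prodi mixtures are, respectively,
\begin{equation}
  \label{twovalues}
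  \sup_{\bfu}\inf_{\Psi}\{\phi(\bfu)-\Dcal_\Psi(\bfu)\}
  \qquad\text{and}\qquad
  \inf_{\Psi}\max_{\bfu}\{\phi(\bfu)-\Dcal_\Psi(\bfu)\}.
\end{equation}
Our example opens a gap between these two numbers. Since $\Psi$ sees only the energy, it cannot tell apart two solutions that cross the same energy levels in opposite directions. The example consists of one solution that dissipates energy anomalously and another, with the same force, that creates it.

This leads to the old problem of the energy equality. The equality holds under additional assumptions on the solution, such as $\bfu\in L^4(0,T;L^4)$ \cite{Lions}; see \cite{CFS, LS} for finer criteria and for the possible concentration of energy at a point. It fails for the solutions of Buckmaster and Vicol \cite{BV}, which are not known to have finite dissipation. The closest earlier result is that of Cheskidov and Luo \cite{CL}, who obtained anomalous dissipation in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ with a force in $L^s(0,T;H^{-1})$ for $s<2$, just outside the reach of the energy estimate. With a force in $L^1(0,T;L^2)$, Albritton, Bru\'e and Colombo \cite{ABC} proved that Leray-Hopf solutions are not unique, and the example of Bru\`e and De Lellis \cite{BDL} concerns the limit of vanishing viscosity. We know of no earlier failure of the energy equality at fixed viscosity with a force in $L^1(0,T;L^2)$.

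Our example is explicit and axisymmetric. A slender jet, whose velocity is linear along its axis, stretches a weak sleeve of swirl wrapped around it, until the jet stops and the sleeve holds its energy. The sleeve has much less mass than the jet, so it is much faster. It is then shortened, slid over a flared surface that turns its swirl into axial motion, and led back to the axis, where it forms a smaller and faster copy of the jet. The forces needed for infinitely many repetitions are summable in $L^1(0,T;L^2)$. The idea of a flow that hands its energy to a smaller copy of itself is Tao's \cite{Tao}, that of steering an ideal fluid by a force which is small in this norm is Shnirelman's \cite{Shn}, and the slender-vortex approximation is classical (see e.g.\ \cite{LA}).

The force in our example is unbounded in time, whereas \cite{FRT13} assumes a bounded force and \cite{FRT19} a steady one. Under those assumptions, and for forces in $L^2(0,T;H^{-1})$, we settle neither question.

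Our main results are the following:
\begin{enumerate}
  \item the two minimax formulas in \eqref{twovalues} (Theorem \ref{thmminimax});
  \item a Leray-Hopf solution, driven by an arbitrarily small force, that loses all of its energy at one instant (Theorem \ref{thmenergy});
  \item a Foias-Prodi statistical solution that is not a Vishik-Fursikov statistical solution (Theorem \ref{thmmain}).
\end{enumerate}

\section{Mathematical framework}

Let $\Omega\subset\RR^3$ be a smooth bounded domain and let $\nu>0$. We study
\begin{equation}
  \label{nse}
  \partial_t\bfu-\nu\Delta\bfu+(\bfu\cdot\nabla)\bfu+\nabla p=\bff,\qquad \nabla\cdot\bfu=0,\qquad \bfu|_{\partial\Omega}=0,
\end{equation}
with $\bff\in L^1(0,T;L^2(\Omega)^3)$. The norm and the inner product of $L^2$ are written $\|\cdot\|$ and $(\cdot,\cdot)$. We denote by $\Vcal$ the smooth, compactly supported, divergence-free fields in $\Omega$, by $H$ and $V$ their closures in $L^2$ and $H^1$, and by $H_{\mathrm w}$ the space $H$ with its weak topology.

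\subsection{Weak solutions}

Set $b(\bfu,\bfv,\bfw)=((\bfu\cdot\nabla)\bfv,\bfw)$ and
\[ \langle\bfF(t,\bfu),\bfw\rangle=(\bff(t),\bfw)-\nu(\nabla\bfu,\nabla\bfw)-b(\bfu,\bfu,\bfw). \]

\begin{defs}
  A \textbf{weak solution} is a function
  \[ \bfu\in C([0,T];H_{\mathrm w})\cap L^2(0,T;V) \]
  such that $\frac{\rmd}{\rmd t}(\bfu,\bfw)=\langle\bfF(t,\bfu),\bfw\rangle$ for every $\bfw\in\Vcal$, and hence for every $\bfw\in V$. It is a \textbf{Leray-Hopf solution} if it is strongly continuous at $t=0$ and
  \begin{equation}
    \label{energyineq}
    \frac{\rmd}{\rmd t}\|\bfu\|^2\leq 2(\bff,\bfu)-2\nu\|\nabla\bfu\|^2
  \end{equation}
  in the sense of distributions on $(0,T)$.
\end{defs}

For $\bfw\in\Vcal$, integration by parts shows that every weak solution obeys
\begin{equation}
  \label{drift}
  |(\bfu(t)-\bfu(t'),\bfw)|\leq C_{\bfw}\int_{t'}^t\left(\|\bff\|+1+\|\bfu\|^2\right)\rmd\tau.
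\end{equation}

\subsection{Statistical solutions}

A \textbf{cylindrical functional} is a compactly supported $C^1$ function of finitely many coordinates $(\bfu,\bfw_j)$, $\bfw_j\in V$. An \textbf{energy test function} is a nonnegative, nondecreasing $\psi\in C^1([0,\infty))$ with bounded derivative.

\begin{defs}
  \label{deffp}
  A \textbf{Foias-Prodi statistical solution} is a measurable family $\{\mu_t\}_{0\leq t\leq T}$ of Borel probability measures on $H$ such that:
  \begin{enumerate}
    \item $\int\|\bfu\|^2\,\rmd\mu_t$ is bounded and $\int\|\nabla\bfu\|^2\,\rmd\mu_t$ is integrable in $t$;
    \item for every cylindrical $\Phi$ and all $t'<t$,
    \[ \int\Phi\,\rmd\mu_t-\int\Phi\,\rmd\mu_{t'}=\int_{t'}^t\int\langle\bfF(\tau,\bfu),\Phi'(\bfu)\rangle\,\rmd\mu_\tau\,\rmd\tau; \]
    \item for every energy test function $\psi$, in the sense of distributions,
    \[ \frac{\rmd}{\rmd t}\int\psi(\|\bfu\|^2)\,\rmd\mu_t\leq 2\int\psi'(\|\bfu\|^2)\left((\bff,\bfu)-\nu\|\nabla\bfu\|^2\right)\rmd\mu_t; \]
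    \item for every such $\psi$, the map $t\mapsto\int\psi(\|\bfu\|^2)\,\rmd\mu_t$ is continuous at $t=0$.
  \end{enumerate}
\end{defs}

\begin{defs}
  \label{defvf}
  A \textbf{Vishik-Fursikov statistical solution} is the family of time marginals of a Borel probability measure on $C([0,T];H_{\mathrm w})$ that is carried by weak solutions satisfying \eqref{energyineq}.
\end{defs}

The definition in \cite{FRT13} also asks for bounds and initial continuity of the mean energy. Omitting them enlarges the class, and so only strengthens Theorem \ref{thmmain}.

\subsection{Auxiliary functionals}

Let $\Tcal$ be the convex cone of finite sums $\Psi(t,\bfu)=\sum_j\theta_j(t)\psi_j(\|\bfu\|^2)$, where $0\leq\theta_j\in C_c^\infty(0,T)$ and the $\psi_j$ are energy test functions. The \textbf{defect} of $\Psi$ along a weak solution is
\[ \Dcal_\Psi(\bfu)=\sum_j\int_0^T\left\{-\theta_j'\,\psi_j(\|\bfu\|^2)+2\theta_j\,\psi_j'(\|\bfu\|^2)\left(\nu\|\nabla\bfu\|^2-(\bff,\bfu)\right)\right\}\rmd t. \]

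\section{Mathematical background}

\subsection{Existence and the energy inequality}

The following is classical; see \cite[Chapter III]{Temam} or \cite[Chapter V]{Sohr}.

\begin{thm}
  \label{thmleray}
  For every $\bfu_0\in H$ and $\bff\in L^1(0,T;L^2)$ there is a Leray-Hopf solution with $\bfu(0)=\bfu_0$. Both $\sup_t\|\bfu(t)\|^2$ and $2\nu\int_0^T\|\nabla\bfu\|^2\,\rmd t$ are at most $(\|\bfu_0\|+\int_0^T\|\bff\|\,\rmd t)^2$.
\end{thm}

\begin{lem}
  \label{lemjump}
  Let $\bfu$ be a weak solution that satisfies \eqref{energyineq} on $(0,T_*)$ and on $(T_*,T)$. Then $\|\bfu\|^2$ has essential one-sided limits $e^-$ and $e^+$ at $T_*$, and
  \[ \Dcal_\Psi(\bfu)\leq\sum_j\theta_j(T_*)\left(\psi_j(e^+)-\psi_j(e^-)\right),\qquad\Psi\in\Tcal. \]
  A weak solution satisfies \eqref{energyineq} on $(0,T)$ if and only if $\Dcal_\Psi(\bfu)\leq0$ for all $\Psi\in\Tcal$.
\end{lem}

\begin{proof}
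  Write \eqref{energyineq} as $e'\leq a$, with $e$ bounded and $a$ integrable. On each interval $e-\int a$ is essentially monotone, so the limits exist. Mollify in time, multiply by $\psi'$ of the mollified $e$, and pass to the limit. This gives $\psi(e)'\leq\psi'(e)a$ on any interval where \eqref{energyineq} holds. Testing with $\theta_j$, cut off near $T_*$ if necessary, gives both bounds on $\Dcal_\Psi$. For the converse take $\psi(e)=e$.
\end{proof}

\subsection{Minimax theorem}

\begin{thm}[Sion \cite{Sion}]
  \label{thmsion}
  Let $A$ and $B$ be convex subsets of topological vector spaces, with $A$ compact. Let $\mathcal{L}:A\times B\to\RR$ be upper semicontinuous and concave in the first variable, and lower semicontinuous and convex in the second. Then $\max_A\inf_B\mathcal{L}=\inf_B\max_A\mathcal{L}$.
\end{thm}

\subsection{Moderate families}

Our construction depends on a small parameter $\eta$. A family of numbers is \textbf{moderate} if it is $O(\eta^{-N})$ for some $N$. A family of smooth functions is moderate if the supremum of each of its derivatives, of order zero or more, is moderate on the set where the function is used. Sums, products and compositions of moderate families are moderate. So are reciprocals and roots of functions that are bounded below by a power of $\eta$, and inverses of functions whose derivative is so bounded. All our cutoff functions are rescalings of fixed ones, with transition widths comparable to powers of $\eta$, and are therefore moderate.

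\section{A minimax formula for ensembles of weak solutions}

Fix the force. Let $\Kcal$ be a nonempty set of weak solutions that are strongly continuous at $t=0$. Assume that $\Kcal$ is bounded in $L^\infty(0,T;H)\cap L^2(0,T;V)$ and compact in $L^2(0,T;H)$, and give it the latter topology. Let $\Pcal(\Kcal)$ be the compact convex set of Borel probability measures on $\Kcal$, and put
\[ \Pcal_\ad(\Kcal)=\left\{\rho\in\Pcal(\Kcal):\ \int\Dcal_\Psi\,\rmd\rho\leq0\ \text{ for all }\Psi\in\Tcal\right\}. \]
A maximum or supremum over the empty set is understood to be $-\infty$.

\begin{thm}
  \label{thmminimax}
  The time marginals of every $\rho\in\Pcal_\ad(\Kcal)$ form a Foias-Prodi statistical solution. Moreover, for every $\phi\in C(\Kcal)$,
  \begin{align}
    \label{fpvalue}
    \max_{\rho\in\Pcal_\ad(\Kcal)}\int\phi\,\rmd\rho&=\inf_{\Psi\in\Tcal}\max_{\bfu\in\Kcal}\{\phi(\bfu)-\Dcal_\Psi(\bfu)\},\\
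    \label{lhvalue}
    \sup_{\substack{\bfu\in\Kcal\\ \text{Leray-Hopf}}}\phi(\bfu)&=\sup_{\bfu\in\Kcal}\inf_{\Psi\in\Tcal}\{\phi(\bfu)-\Dcal_\Psi(\bfu)\}.
  \end{align}
\end{thm}

\begin{proof}
  \textbf{The marginals.} By \eqref{drift}, the functions $(\bfu(t),\bfw)$, $\bfu\in\Kcal$, are equicontinuous for each $\bfw\in\Vcal$. So $(t,\bfu)\mapsto\bfu(t)$ is continuous into $H_{\mathrm w}$, and hence Borel into $H$. Condition (1) of Definition \ref{deffp} follows from the bounds on $\Kcal$. Condition (2) is the chain rule along each solution, averaged with Fubini's theorem. Condition (3) is the definition of $\Pcal_\ad(\Kcal)$, and (4) follows by dominated convergence.

  \smallskip
  \noindent\textbf{The defect is bounded and lower semicontinuous.} Boundedness is clear. If $\bfu_n\to\bfu$ in $\Kcal$, a subsequence converges in $H$ for almost every $t$. Fatou's lemma applies to the terms containing $\|\nabla\bfu_n\|^2$, and dominated convergence to the others.

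  \smallskip
  \noindent\textbf{Proof of \eqref{fpvalue}.} We follow the steps of \cite{TGD, RT}:
  \begin{subequations}
  \begin{align}
    \max_{\rho\in\Pcal_\ad(\Kcal)}\int\phi\,\rmd\rho
    &=\max_{\rho\in\Pcal(\Kcal)}\inf_{\Psi\in\Tcal}\int(\phi-\Dcal_\Psi)\,\rmd\rho\label{stepa}\\
    &=\inf_{\Psi\in\Tcal}\max_{\rho\in\Pcal(\Kcal)}\int(\phi-\Dcal_\Psi)\,\rmd\rho\label{stepb}\\
    &=\inf_{\Psi\in\Tcal}\max_{\bfu\in\Kcal}\{\phi(\bfu)-\Dcal_\Psi(\bfu)\}.\label{stepc}
  \end{align}
  \end{subequations}
  Since $\Tcal$ is a cone, the infimum in \eqref{stepa} equals $\int\phi\,\rmd\rho$ when $\rho\in\Pcal_\ad(\Kcal)$ and $-\infty$ otherwise. For \eqref{stepb}, apply Theorem \ref{thmsion} with $B=\{\Dcal_\Psi:\Psi\in\Tcal\}$ in the uniform norm. The integral is affine in each variable, continuous in $\Dcal_\Psi$, and upper semicontinuous in $\rho$. For \eqref{stepc}, take the Dirac mass at a maximum point of the integrand.

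  \smallskip
  \noindent\textbf{Proof of \eqref{lhvalue}.} By Lemma \ref{lemjump}, the infimum equals $\phi(\bfu)$ if $\bfu$ is a Leray-Hopf solution and $-\infty$ if it is not.
\end{proof}

\section{Concentration of energy by a small force}

The goal of this section is the following inviscid statement.

\begin{thm}
  \label{thmbubble}
  There is $q\in(1,2]$ with the following property. For all $a,\delta>0$ there are $T_*\leq\delta$, a divergence-free field $\bfv$ and a pressure $p$ on $\RR^3\times[0,T_*)$ such that:
  \begin{enumerate}
    \item $\bfv$ and $p$ are smooth in $\bfx$, and $\bfv$ is locally Lipschitz in $t$, together with its space derivatives;
    \item their supports lie in $\{|\bfx|<\delta\}$ and shrink to the origin as $t\to T_*$;
    \item $\bfg=\partial_t\bfv+(\bfv\cdot\nabla)\bfv+\nabla p$ and $\Delta\bfv$ belong to $L^q(0,T_*;L^2)$, and $\int_0^{T_*}(\|\bfg\|+\|\Delta\bfv\|)\,\rmd t\leq\delta$;
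    \item $\|\bfv(t)\|\to a$ as $t\to T_*$, and $|\,\|\bfv(t)\|-a|\leq\delta$ for all $t$.
  \end{enumerate}
\end{thm}

\subsection{Slender flows}

Let $(r,\vartheta,z)$ be cylindrical coordinates and $y=r^2/2$. Until Section \ref{seccascade}, $\|\cdot\|$ is the norm of $L^2((0,\infty)\times\RR,\rmd y\,\rmd z)$. A \textbf{state} is a pair $(w,v)$ in this space, standing for the axial and the azimuthal velocity.

A \textbf{slender flow} is a pair $(G,\Gamma)$ of smooth, compactly supported functions on $(0,\infty)\times\RR\times[t',t'']$. We set
\begin{gather*}
  w=G_y,\qquad v=\frac{\Gamma}{\sqrt{2y}},\qquad \rmD=\partial_t-G_z\partial_y+G_y\partial_z,\\
  p=-\int_y^\infty\frac{\Gamma^2}{4y'^2}\,\rmd y',\qquad R=\left(\rmD w+p_z,\ \frac{\rmD\Gamma}{\sqrt{2y}}\right).
\end{gather*}
We call $R$ the residual and $\int\|R\|\,\rmd t$ the \textbf{cost} of the flow.

A \textbf{chain} from a state $X$ to a state $X'$ is a finite list of slender flows. Its cost is the sum of their costs and of the norms of its jumps. The jumps are those from $X$ to the first initial state, from each final state to the next initial state, and from the last final state to $X'$. A slender flow is moderate if $G$, $\Gamma$, the duration, and the supremum of $|z|+y+1/y$ on the supports are moderate.

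For $\alpha,\beta,U>0$, let $\Scal_{\alpha,\beta,U}$ send $(G,\Gamma)$ to
\[ (U\beta\, G,\ U\beta^{1/2}\,\Gamma)(y/\beta,\,z/\alpha,\,Ut/\alpha). \]
It sends a state $X$ to $UX(y/\beta,z/\alpha)$, and multiplies norms of states and costs by $U(\alpha\beta)^{1/2}$. The \textbf{jet} $\Ncal_{\alpha,\beta}$ is the state
\[ w=(\alpha\beta)^{-1/2}\,\frac{z}{\alpha}\,\one_{\{|z|<\alpha,\ 0<y<\beta\}},\qquad v=0. \]
Its squared norm is $2/3$ for all $\alpha$ and $\beta$.

\subsection{Moving a slab of fluid}

All our flows move one slab of fluid along a fixed surface $y=b(z)$. The data are moderate, and consist of:
\begin{itemize}
  \item a trajectory $Z(s,t)$ for each label $s$ in a union $I$ of at most two bounded open intervals, injective in $s$, with $J=Z_s\geq\eta^N$, on a time interval of moderate length;
  \item the surface $b(z)\geq0$;
  \item a mass $m(s)$, which is the fourth power of a moderate function with compact support in $I$;
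  \item a swirl $\gamma(Y,s)$, which vanishes unless $\eta^N\leq Y\leq m(s)$.
\end{itemize}
At each time, the change of variables
\begin{equation}
  \label{labels}
  z=Z(s,t),\qquad y=b(z)+Y/J
\end{equation}
satisfies $\rmd y\,\rmd z=\rmd Y\rmd s$. The \textbf{slab} $\Sigma$ is the image of $\{0<Y<m(s)\}$.

\begin{lem}
  \label{lemslab}
  For every $j$ there is a moderate slender flow such that $\Gamma=\gamma(Y,s)$, $\rmD\Gamma=0$ and, at all times,
  \[ \|w-Z_t\one_\Sigma\|+\|\rmD w-Z_{tt}\one_\Sigma\|\leq\eta^j. \]
  Its pressure satisfies
  \begin{equation}
    \label{pz}
    p_z=-\frac{Q_s}{J}-\frac{\gamma^2}{4y^2}\left(b'(z)-\frac{YJ_s}{J^3}\right),\qquad
    Q(Y,s)=\frac1J\int_Y^\infty\frac{\gamma(Y',s)^2}{4(b(Z)+Y'/J)^2}\,\rmd Y'.
  \end{equation}
\end{lem}

\begin{proof}
  Regard $W=Z_t$ and the thickness $d=m/J$ as functions of $(z,t)$. Then $d_t+(dW)_z=0$ and $W_t+WW_z=Z_{tt}$. Let $\kappa$ be a high power of $\eta$, and let $M$ denote moderate quantities independent of $\kappa$. Since $d$ is a fourth power, $|d_z|\leq Md^{3/4}$.

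  Choose a smooth $K$ with $K(x)=0$ for $x\leq\kappa/2$, $K(x)=x$ for $x\geq\kappa$, and $|K'|+\kappa|K''|\leq C$. With $x=y-b(z)$, define
  \[ G=WA,\qquad A=K(x)-K(x-d). \]
  This vanishes where $d=0$ or $y\leq\kappa/2$, and $w=W(K'(x)-K'(x-d))$. Direct computation gives
  \begin{align*}
    \rmD x&=-W_zA-Wd_zK'(x-d),\\
    \rmD(x-d)&=W_z(d-A)+Wd_z(1-K'(x)),\\
    \rmD w&=\left(Z_{tt}+(w-W)W_z\right)\left(K'(x)-K'(x-d)\right)\\
    &\qquad+W\left(K''(x)\,\rmD x-K''(x-d)\,\rmD(x-d)\right).
  \end{align*}

  Where $\kappa\leq x\leq d$, we have $w=W$, $\rmD w=Z_{tt}$, $\rmD x=-W_zx$ and $\rmD d=-W_zd$. There $s$ and $Y=m(s)x/d$ are annihilated by $\rmD$. This region contains the support of $\gamma$ if $\kappa$ is small, so $\rmD\Gamma=0$. Where $x<0$ or $x>d+\kappa$, we have $w=0$.

  The remaining set, where $0\leq x\leq\kappa$ or $0\leq x-d\leq\kappa$, has area at most $M\kappa$ over the support of $d$. If $K''(x)\neq0$, then $|A|\leq C\kappa$, and $K'(x-d)\neq0$ forces $d\leq\kappa$. If $K''(x-d)\neq0$, then $|d-A|\leq C\kappa$, and $K'(x)\neq1$ forces $d\leq\kappa$. In the two cases, respectively, $|\rmD x|\leq M\kappa^{3/4}$ and $|\rmD(x-d)|\leq M\kappa^{3/4}$. Hence $|w|\leq M$ and $|\rmD w|\leq M\kappa^{-1/4}$ on this set, and its contribution to the error is at most $M\kappa^{1/4}$.

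  Above the slab, $G=Wd$ is independent of $y$. To make the support compact, multiply $G$ by a fixed cutoff function of $\kappa y$ that equals $1$ for $\kappa y\leq1$. This creates values of $w$ and $\rmD w$ of size $M\kappa$ on an area $M/\kappa$, hence an error $M\kappa^{1/2}$. Now fix $\kappa$ small enough.

  Finally, $p=-Q$ in the variables \eqref{labels}. Formula \eqref{pz} follows from the chain rule and $p_y=\gamma^2/(4y^2)$.
\end{proof}

Since $j$ is arbitrary, we may compute as if the state were $(Z_t\one_\Sigma,\gamma/\sqrt{2y})$ and the cost were $\int\|Z_{tt}\one_\Sigma+p_z\|\,\rmd t$.

\subsection{One cycle}

\begin{prop}
  \label{propcycle}
  There is an integer $c\geq12$ such that, for all small $\eta$, a chain of four moderate slender flows leads from $\Ncal_{1,1}$ to $\Ncal_{\eta^c,\eta^{2c+2}}$ at cost $O(\eta^{1/2})$.
\end{prop}

\begin{proof}
  In this proof $M$ denotes a quantity bounded by $C\eta^{-N}$, with $N$ \emph{independent of $c$}. Set
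  \begin{gather*}
    \Lambda_1=1+\frac1{2\eta},\qquad t_1=\eta^{-3},\qquad t_2=\eta^{-5},\\
    \lambda=\frac{\eta^c}{\Lambda_1t_2},\qquad k=\eta^{2c+2}\Lambda_1t_2,\qquad h=\lambda k=\eta^{3c+2}.
  \end{gather*}
  Each of $\lambda$, $k$, $h$ and $k/\lambda$ is at most $\eta^{c-10}$.

  Let $\sigma(s)=((3s-s^3)/2)^{1/3}$, an odd increasing bijection of $[-1,1]$, and let $S$ be its inverse. Then
  \begin{equation}
    \label{sigma}
    2\sigma^2\sigma'=1-s^2,\qquad 2(1-\sigma^3)=(1-s)^2(2+s).
  \end{equation}
  Put $I=\{\eta/2<|\sigma|<1-\eta/2\}$ and $I_0=\{\eta\leq|\sigma|\leq1-\eta\}$. By \eqref{sigma}, $S$ is moderate on $I$, with $C^{-1}\eta^2\leq S'\leq C\eta^{-1/2}$, and $\eta^4\leq|S|\leq1-2\eta$ on $I_0$.

  The \textbf{sleeve} $X_*$ is the state with $w=0$, with $v=|\sigma|$ on
  \[ \{z=S(\sigma)/\lambda,\quad 1<y<1+\lambda k/S'(\sigma),\quad\sigma\in I_0\}, \]
  and with $v=0$ elsewhere. Let $\Scal_*=\Scal_{\lambda\Lambda_1,\,1/\Lambda_1,\,h^{-1/2}}$, which multiplies costs by $k^{-1/2}$. Step 1 leads from $\Ncal_{1,1}$ to $\Scal_*X_*$. Steps 2--4 start from $X_*$ and are rescaled by $\Scal_*$ at the end.

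  \smallskip
  \noindent\textbf{Step 1: the jet gives its energy to the sleeve.}

  Take labels $s\in(-2,2)$, $b=0$, and
  \[ Z=\Lambda(t)s,\qquad\Lambda(t)=1+t-\eta t^2/2,\qquad 0\leq t\leq1/\eta. \]
  Let $0\leq m\leq1+\eta$ equal $1+\eta$ on $[-1,1]$ and vanish for $|s|\geq1+\eta$. Let
  \[ P(s)=\tfrac{\eta}{2}(1-s^2)\chi_1(s)^2, \]
  where the cutoff $\chi_1$ equals $1$ for $|s|\leq1-2\eta$ and $0$ for $|s|\geq1-\eta$. Thus $|P'|\leq C\eta$.

  Let $n(s)$ be moderate, equal to $\sigma'(s)$ for $\eta^4\leq|s|<1$, with $1\leq n\leq\eta^{-3}$ for $|s|\leq\eta^4$. Then $hn\leq\eta$. Choose a moderate $\varphi_1\in C_c^\infty(0,1)$ with $0\leq\varphi_1\leq2$, $\int\varphi_1^2=1$ and $\int_0^1(\varphi_1-1)^2\leq C\eta$. Define
  \[ \gamma=2Y\left(\frac{P(s)}{hn(s)}\right)^{1/2}\varphi_1(\xi),\qquad\xi=\frac{Y-1}{hn(s)}. \]

  Here $J=\Lambda$ and $y=Y/\Lambda$, so \eqref{pz} gives $Q=\Lambda P(s)\int_\xi^\infty\varphi_1^2$ and $p_z=-Q_s/\Lambda$. For $Y\leq1$ and $|s|\leq1-2\eta$ we get $p_z=-P'=\eta s=-Z_{tt}$, so the residual vanishes there. Elsewhere it is $O(\eta)$ on a set of area $O(\eta)$, except in $\{0<\xi<1\}$, where it is at most $M$ on an area $Mh$. The cost is thus at most $C\eta^{1/2}+Mh^{1/2}$.

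  The azimuthal velocity is given by $v^2=2Y\Lambda P\varphi_1(\xi)^2/(hn)$, and $\rmd Y\rmd s=hn\,\rmd\xi\,\rmd s$. At $t=0$ this yields $\|v\|^2\leq C\eta$, so the initial state is within $C\eta^{1/2}$ of $\Ncal_{1,1}$.

  At $t=1/\eta$ we have $Z_t=0$ and $\Lambda=\Lambda_1$. For $s\in S(I_0)$, \eqref{sigma} gives
  \[ v=h^{-1/2}|\sigma(s)|\,\big((1+2\eta)Y\big)^{1/2}\varphi_1(\xi). \]
  The other labels contribute at most $C\int_{[-1,1]\setminus I_0}\sigma^2\,\rmd\sigma\leq C\eta$ to $\|v\|^2$. On the other hand, $\Scal_*X_*$ has $v=h^{-1/2}|\sigma(s)|$ exactly on $\{0<\xi<1,\ s\in S(I_0)\}$. Therefore the final state is within $C\eta^{1/2}$ of $\Scal_*X_*$.

  \smallskip
  \noindent\textbf{Step 2: the sleeve is shortened.}

  From now on the label is $\sigma\in I$. Let $0\leq m\leq k$ equal $k$ on $I_0$ and vanish at distance at least $\lambda$ from $I_0$. Set
  \[ \gamma=\sqrt2\,|\sigma|\,\chi(\sigma)\,\varphi(Y/k). \]
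  The cutoffs $\chi$ and $\varphi$ take values in $[0,1]$ and are supported in $I_0$ and $[\lambda/2,1-\lambda/2]$. They equal $1$ at distance at least $\lambda$ from the complements of $I_0$ and $(0,1)$, respectively, and $\int|\chi'|^2\leq C/\lambda$. Thus $v=|\sigma|\chi\varphi/\sqrt y$.

  Take $b=1$ and $Z=\Lambda(t)S(\sigma)$, where $\Lambda$ now decreases from $1/\lambda$ to $1$ at the constant rate $\eta$. Since $|Z_t|\leq\eta$, the initial state is within $k^{1/2}(C\eta+C\lambda^{1/2}+Mk)$ of $X_*$.

  We have $Z_{tt}=0$ and $J=\Lambda S'$. The integral defining $Q$ extends over an interval of length at most $k$, so \eqref{pz} gives
  \[ |p_z|\leq Mk(1+|\chi'|)\Lambda^{-2}. \]
  No derivative of $\varphi$ appears. The pressure vanishes for $y\geq2$, and $\rmd z\leq M\Lambda\,\rmd\sigma$. Hence $\|p_z\|\leq Mk\lambda^{-1/2}\Lambda^{-3/2}$. Since $\int_1^\infty\Lambda^{-3/2}\,\rmd\Lambda=2$, the cost is at most $Mk\lambda^{-1/2}$.

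  \smallskip
  \noindent\textbf{Step 3: a flared surface turns swirl into axial motion.}

  Keep $m$ and $\gamma$, and put $L=2\eta^{-3}$. Let $b\geq0$ be even, equal to $1$ on $[0,1]$, nondecreasing on $[1,2]$, equal to $\eta^{-2}$ on $[2,L]$, and zero on $[L+1,\infty)$. Define an odd function $\zeta$ by $\zeta(0)=0$ and
  \[ \zeta'=\left(1+\eta^2-1/b(\zeta)\right)^{1/2}\ \text{ while }|\zeta|\leq2,\qquad\zeta'=1\ \text{ afterwards}. \]
  Then $\zeta$ is smooth and moderate, and $\eta\leq\zeta'\leq1$. Moreover $\zeta(\tau)=\eta\tau$ for $|\tau|\leq1/\eta$, and $|\zeta(\tau)-\tau|\leq2/\eta$ for all $\tau$. Set
  \begin{equation}
    \label{traj}
    Z=\zeta\big(\sigma t+S(\sigma)/\eta\big),\qquad0\leq t\leq t_1.
  \end{equation}
  This is increasing in $\sigma$, with $J\geq S'$. At $t=0$ we have $Z=S$ and $Z_t=\eta\sigma$, so the jump from Step 2 has norm at most $C\eta k^{1/2}$.

  For $t\leq t_1$ we have $|Z|\leq L$, and hence $b(Z)\geq1$ and $Z_{tt}=\sigma^2b'(Z)/(2b(Z)^2)$. In the slab $y=b(Z)+O(Mk)$. Thus \eqref{pz} gives
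  \[ Z_{tt}\one_\Sigma+p_z=\frac{\sigma^2b'}{2b^2}\,(1-\chi^2\varphi^2)\one_\Sigma+O\big(Mk(1+|\chi'|)\big), \]
  and the left side is supported in a set on which $y$ and $|z|$ are at most $M$. The part of $\Sigma$ where $\chi\varphi\neq1$ has area at most $Ck\lambda$. The cost is therefore at most $M(k\lambda)^{1/2}+Mk\lambda^{-1/2}$.

  \smallskip
  \noindent\textbf{Step 4: the fluid returns to the axis.}

  At $t=t_1$ we have $|\sigma|t_1\geq2/\eta$, so $2\leq|Z|\leq L$ for all labels. Then $y\geq\eta^{-2}$ and $|v|\leq\eta$ in the slab. We replace $\gamma$ by zero, which is a jump of norm at most $C\eta k^{1/2}$.

  Continue with \eqref{traj} for $t_1\leq t\leq t_2$. Now $Z_{tt}=0$ and $p=0$, so the cost vanishes. At $t=t_2$ we have $|Z|\geq L+1$, so $b(Z)=0$, and
  \[ Z_t=\sigma=z/t_2+O(\eta^4),\qquad J=t_2\big(1+O(\eta^3)\big). \]
  The slab differs from the rectangle $\{|z|<t_2,\ 0<y<k/t_2\}$ by a set of area $O(\eta k)$. So the final state is within $C(\eta k)^{1/2}$ of the state with $w=z/t_2$ on this rectangle and $v=0$. By the choice of $\lambda$ and $k$, the map $\Scal_*$ sends the latter to $\Ncal_{\eta^c,\eta^{2c+2}}$.

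  \smallskip
  \noindent\textbf{Conclusion.}

  After Steps 2--4 are rescaled, the total cost is at most
  \[ C\eta^{1/2}+M\left(h^{1/2}+\lambda^{1/2}+(k/\lambda)^{1/2}+k\right)\leq C\eta^{1/2}+M\eta^{(c-10)/2}. \]
  The exponent in $M$ does not depend on $c$, so a large $c$ makes this $O(\eta^{1/2})$.
\end{proof}

\subsection{The cascade}
\label{seccascade}

\begin{proof}[Proof of Theorem \ref{thmbubble}]
  Fix $c$, and let $M$ now denote moderate quantities of the chain in Proposition \ref{propcycle}. A slender flow defines a smooth, compactly supported, divergence-free field in $\RR^3$,
  \[ \bfv=v_r\bfe_r+v\,\bfe_\vartheta+w\,\bfe_z,\qquad v_r=-G_z/r. \]
  Its pressure is smooth, being independent of $y$ near the axis, and $p_r=v^2/r$. Consequently
  \begin{equation}
    \label{euler}
    \partial_t\bfv+(\bfv\cdot\nabla)\bfv+\nabla p=(\rmD v_r)\,\bfe_r+\frac{\rmD\Gamma}{r}\,\bfe_\vartheta+(\rmD w+p_z)\,\bfe_z.
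  \end{equation}
  Since $\rmd\bfx=\rmd y\,\rmd\vartheta\,\rmd z$, norms in $\RR^3$ and in the half-plane differ by the factor $\sqrt{2\pi}$.

  \smallskip
  \noindent\textbf{One stage.}

  Apply $\Scal_{\alpha,\beta,U}$ to the chain, with
  \[ \alpha=\eta^{c\ell},\qquad\beta=\eta^{(2c+2)\ell},\qquad U=(\alpha\beta)^{-1/2}, \]
  where $\ell\geq1$ is to be chosen. The cost is unchanged. The radial velocity acquires an extra factor $\beta^{1/2}/\alpha=\eta^\ell$, so
  \[ \sup_t\|v_r\|+\int\|\rmD v_r\|\,\rmd t\leq M\eta^\ell. \]
  The duration is at most $M\alpha/U$, the supports lie within $M\alpha$ of the origin, and $\|\Delta\bfv\|\leq M/\beta$. In particular,
  \[ \int\|\Delta\bfv\|\,\rmd t\leq M\alpha^{3/2}\beta^{-1/2}=M\eta^{(c/2-1)\ell}\leq M\eta^\ell. \]
  The exponent in $M$ does not depend on $\ell$. We fix $\ell$ so that all these bounds, except the one on $\|\Delta\bfv\|$ at a fixed time, are at most $\eta$. By \eqref{euler}, $\int\|\bfg\|\,\rmd t\leq C\eta^{1/2}$ along the four flows, and all jumps have norm at most $C\eta^{1/2}$ in $L^2(\RR^3)$.

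  \smallskip
  \noindent\textbf{Joining the stages.}

  Let $\eta_{n+1}=\eta_n^{1+1/\ell}$, and let stage $n$ be the one just built with $\eta=\eta_n$. Then $\alpha_{n+1}=\alpha_n\eta_n^c$ and $\beta_{n+1}=\beta_n\eta_n^{2c+2}$. So the jet at which stage $n$ ends is exactly the jet from which stage $n+1$ starts.

  Run the stages in succession. Bridge each jump, from a field $\bfv^-$ to a field $\bfv^+$, by linear interpolation in time with zero pressure. Both fields and their derivatives are bounded by powers of $1/\eta_n$. If the interpolation lasts for a sufficiently high fixed power of $\eta_n$, it contributes at most $\|\bfv^+-\bfv^-\|+\eta_n$ to $\int(\|\bfg\|+\|\Delta\bfv\|)\,\rmd t$.

  Stage $n$, with its bridges, thus lasts at most $C\eta_n$ and is supported in $\{|\bfx|\leq\eta_n\}$. For a fixed $N\geq1$, it satisfies
  \[ \int(\|\bfg\|+\|\Delta\bfv\|)\,\rmd t\leq C\eta_n^{1/2},\qquad\sup_t(\|\bfg\|+\|\Delta\bfv\|)\leq\eta_n^{-N}. \]
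  With $q=1+1/(4N)$, its contribution to $\int(\|\bfg\|+\|\Delta\bfv\|)^q\,\rmd t$ is at most $C\eta_n^{1/4}$. Since $\eta_n\leq\eta_0^{1+n/\ell}$, the sum $\sum_n\eta_n^{1/4}$ is finite and tends to zero with $\eta_0$. This proves (1)--(3).

  Finally, $|\frac{\rmd}{\rmd t}\|\bfv\||\leq\|\bfg\|$, and $\|\bfv\|=(4\pi/3)^{1/2}+O(\eta_n^{1/2})$ at the start of stage $n$. This proves (4) for $a=(4\pi/3)^{1/2}$. Other values follow by replacing $\bfv(\bfx,t)$ with $\varkappa\bfv(\bfx,\varkappa t)$ for a constant $\varkappa$, and decreasing $\eta_0$.
\end{proof}

\section{The Navier-Stokes equations}

The exponent $q$ below is that of Theorem \ref{thmbubble}. We use two consequences of that theorem. First, $\bfv(t)\rightharpoonup0$ in $L^2$ as $t\to T_*$, because the supports shrink to a point. Second,
\begin{equation}
  \label{enstrophy}
  \int_0^{T_*}\|\nabla\bfv\|^2\,\rmd t\leq\int_0^{T_*}\|\bfv\|\,\|\Delta\bfv\|\,\rmd t\leq(a+\delta)\delta.
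\end{equation}
Fix a ball $B(\bfx_0,2r_0)\subset\Omega$, and always take $\delta<r_0$.

\subsection{Failure of the energy equality}

\begin{thm}
  \label{thmenergy}
  Let $\nu,T,a,\varepsilon>0$. There are a force $\bff\in L^q(0,T;L^2)$ with $\int_0^T\|\bff\|\,\rmd t\leq\varepsilon$, a time $T_*\in(0,T)$, and a Leray-Hopf solution $\bfu$ of \eqref{nse} with $\bfu(0)\in\Vcal$, such that
  \[ \lim_{t\uparrow T_*}\|\bfu(t)\|=a,\qquad\bfu(t)=0\quad\text{for }t\geq T_*. \]
  In particular, for $t\geq T_*$,
  \[ \|\bfu(t)\|^2+2\nu\int_0^t\|\nabla\bfu\|^2\,\rmd\tau=\|\bfu(0)\|^2+2\int_0^t(\bff,\bfu)\,\rmd\tau-a^2. \]
\end{thm}

\begin{proof}
  Take $\delta$ small and center the field of Theorem \ref{thmbubble} at $\bfx_0$. Set $\bfu=\bfv$ and $\bff=\bfg-\nu\Delta\bfv$ before $T_*$, and $\bfu=\bff=0$ afterwards. Then $\bfu$ is weakly continuous, lies in $L^2(0,T;V)$ by \eqref{enstrophy}, and solves \eqref{nse} on both sides of $T_*$. So it is a weak solution. The energy equality holds on each side, and the energy jumps down by $a^2$ at $T_*$.
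\end{proof}

\subsection{The two notions of statistical solution}

Fix $\bfw\in\Vcal$ with $\|\bfw\|=1$, and let $\mathcal{O}(\bfu)=(\bfu,\bfw)^2\|\bfu\|^2$. Given $0<T_*<T$, consider the observable on trajectories
\[ \phi(\bfu)=\frac1{T-T_*}\int_{T_*}^T\mathcal{O}(\bfu(t))\,\rmd t-\frac1{T_*}\int_0^{T_*}\mathcal{O}(\bfu(t))\,\rmd t. \]
Its mean over an ensemble depends only on the time marginals $\mu=\{\mu_t\}$. We denote this mean by $\phi[\mu]$.

\begin{thm}
  \label{thmmain}
  Let $\nu>0$ and $0<\varepsilon<1/3$. There are times $0<T_*<T$ and a force $\bff\in L^q(0,T;L^2)$ with $\int_0^T\|\bff\|\,\rmd t\leq\varepsilon$ such that, among statistical solutions carried at all times by the ball $\{\|\bfu\|\leq3\}$:
  \begin{enumerate}
    \item some Foias-Prodi statistical solution has $\phi[\mu]\geq1/3$;
    \item every Vishik-Fursikov statistical solution has $\phi[\mu]\leq\varepsilon$.
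  \end{enumerate}
  In particular, there is a Foias-Prodi statistical solution that is not a Vishik-Fursikov statistical solution.
\end{thm}

\begin{proof}
  We construct two weak solutions $\bfu_1$ and $\bfu_2$ with the same force. The force is adapted to $\bfu_2$ before $T_*$ and to $\bfu_1$ after $T_*$. Constants depend only on $\Omega$, $\nu$, $r_0$ and $\bfw$, and $o(1)$ refers to $\delta\to0$.

  \smallskip
  \noindent\textbf{Step 1: before $T_*$.}

  On $[0,T_*]$, let $\bfu_2$ and $\bff$ be as in the proof of Theorem \ref{thmenergy}, with $a=2$. Let $\bfu_1$ be a Leray-Hopf solution with this force and $\bfu_1(0)=\bfw$. By Theorem \ref{thmleray}, $\|\bfu_1(t)\|\leq1+o(1)$.

  \smallskip
  \noindent\textbf{Step 2: after $T_*$.}

  Apply Theorem \ref{thmbubble} with $a=1$ to obtain $\tilde\bfv$ and $\tilde\bfg$ on $[0,\tilde T)$, and put $T=T_*+\tilde T$. For a center $\bfx_1\in B(\bfx_0,r_0)$ and $T_*<t\leq T$, reverse time:
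  \[ \bfv(\bfx,t)=-\tilde\bfv(\bfx-\bfx_1,T-t),\qquad\bfg(\bfx,t)=\tilde\bfg(\bfx-\bfx_1,T-t). \]
  Then $\partial_t\bfv+(\bfv\cdot\nabla)\bfv-\bfg$ is a gradient. As $t\downarrow T_*$, we have $\bfv(t)\rightharpoonup0$ and $\|\bfv(t)\|\to1$.

  Let $\bfU$ be an unforced Leray-Hopf solution on $[T_*,T]$ with $\bfU(T_*)=\bfu_1(T_*)$. On $(T_*,T]$, define
  \[ \bfu_1=\bfU+\bfv,\qquad\bff=\bfg-\nu\Delta\bfv+(\bfU\cdot\nabla)\bfv+(\bfv\cdot\nabla)\bfU. \]
  We choose $\bfx_1$ by averaging. By Fubini's theorem,
  \begin{multline*}
    \int_{B(\bfx_0,r_0)}\int_{T_*}^T\left(\|(\bfU\cdot\nabla)\bfv\|^2+\|(\bfv\cdot\nabla)\bfU\|^2\right)\rmd t\,\rmd\bfx_1\\
    \leq\int_{T_*}^T\left(\|\bfU\|^2\|\nabla\bfv\|^2+\|\bfv\|^2\|\nabla\bfU\|^2\right)\rmd t\leq C,
  \end{multline*}
  where we used \eqref{enstrophy} and Theorem \ref{thmleray}. So for some $\bfx_1$ the last two terms of $\bff$ have norm at most $C$ in $L^2(T_*,T;L^2)$. With this choice,
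  \[ \bff\in L^q(0,T;L^2),\qquad\int_0^T\|\bff\|\,\rmd t\leq C\delta^{1/2}. \]
  On $[T_*,T]$, let $\bfu_2$ be a Leray-Hopf solution with this force and $\bfu_2(T_*)=0$.

  Both $\bfu_1$ and $\bfu_2$ are weakly continuous at $T_*$, so they are weak solutions on $[0,T]$. They are strongly continuous at $t=0$, and their norms are at most $2+o(1)\leq3$.

  \smallskip
  \noindent\textbf{Step 3: the defects compensate.}

  We check that $\bfu_1$ satisfies \eqref{energyineq} on $(T_*,T)$; on the other three pieces this holds by construction. The field $\bfv$ is an admissible test function for $\bfU$ on compact subintervals, so
  \[ \frac12\frac{\rmd}{\rmd t}\|\bfu_1\|^2\leq-\nu\|\nabla\bfU\|^2-\nu(\nabla\bfU,\nabla\bfv)-b(\bfU,\bfU,\bfv)+(\partial_t\bfv,\bfu_1). \]
  The definition of $\bff$ and the antisymmetry of $b$ in its last two arguments give
  \[ (\partial_t\bfv,\bfu_1)=(\bff,\bfu_1)-\nu(\nabla\bfv,\nabla\bfu_1)-b(\bfU,\bfv,\bfU). \]
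  The two remaining trilinear terms cancel, and \eqref{energyineq} follows.

  At $T_*$, the energy of $\bfu_2$ jumps from $e_2^-=4$ to $e_2^+=0$. Since $\bfU$ is strongly continuous at $T_*$ and $\bfv\rightharpoonup0$, the energy of $\bfu_1$ jumps from some $e_1^-\geq0$ to $e_1^+=\|\bfu_1(T_*)\|^2+1\leq4$. For nondecreasing $\psi$, this gives
  \[ \psi(e_1^+)-\psi(e_1^-)+\psi(e_2^+)-\psi(e_2^-)\leq0. \]
  Lemma \ref{lemjump} now shows that
  \begin{equation}
    \label{compensate}
    \Dcal_\Psi(\bfu_1)+\Dcal_\Psi(\bfu_2)\leq0\qquad\text{for all }\Psi\in\Tcal.
  \end{equation}

  \smallskip
  \noindent\textbf{Step 4: proof of (1).}

  By \eqref{drift}, $(\bfu_1(t),\bfw)=1+o(1)$ on $[0,T]$ and $(\bfU(t),\bfw)=1+o(1)$ on $[T_*,T]$. As $\|\bfU\|\leq1+o(1)$, it follows that $\|\bfU-\bfw\|=o(1)$. The support of $\bfv$ has diameter at most $2\delta$, so $(\bfv,\bfw)=o(1)$. Hence $\|\bfu_1\|^2$ equals $1+o(1)$ before $T_*$ and $2+o(1)$ after $T_*$, and $\phi(\bfu_1)=1+o(1)$. Similarly $(\bfu_2(t),\bfw)=o(1)$, so $\phi(\bfu_2)=o(1)$.

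  Let $\Kcal=\{\bfu_1,\bfu_2\}$. For small $\delta$ and every $\Psi\in\Tcal$, \eqref{compensate} implies
  \[ \max_{\bfu\in\Kcal}\{\phi(\bfu)-\Dcal_\Psi(\bfu)\}\geq\frac{\phi(\bfu_1)+\phi(\bfu_2)}{2}\geq\frac13. \]
  By \eqref{fpvalue}, some $\rho\in\Pcal_\ad(\Kcal)$ has $\int\phi\,\rmd\rho\geq1/3$. By Theorem \ref{thmminimax}, its marginals form the required Foias-Prodi solution.

  \smallskip
  \noindent\textbf{Step 5: proof of (2).}

  Let $\bfu$ be any weak solution that satisfies \eqref{energyineq} on $(0,T)$ and has $\|\bfu(t)\|\leq3$ for all $t$. By \eqref{drift}, $(\bfu(t),\bfw)=(\bfu(0),\bfw)+o(1)$. By \eqref{energyineq}, $\|\bfu(t)\|^2\leq\|\bfu(t')\|^2+o(1)$ for almost all $t'<t$. Both errors are uniform in $\bfu$, so $\phi(\bfu)\leq\varepsilon$ for small $\delta$.

  Now take a measure as in Definition \ref{defvf} whose marginals are carried by the ball. Almost every trajectory lies in the ball at all rational times, hence at all times by weak continuity. Integrating the bound $\phi(\bfu)\leq\varepsilon$ proves (2).
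\end{proof}

\begin{rmk}
  Steps 4 and 5 show that the two numbers in \eqref{twovalues} differ for every family $\Kcal$ as in Theorem \ref{thmminimax} that contains $\bfu_1$ and $\bfu_2$ and lies in the ball. For the two-point family one can also write down a measure directly. By \eqref{compensate},
  \[ \mu_t=\tfrac12\delta_{\bfu_1(t)}+\tfrac12\delta_{\bfu_2(t)} \]
  is a Foias-Prodi solution as in (1), and its initial measure is carried by two smooth fields.
\end{rmk}

\begin{rmk}
  Condition (3) of Definition \ref{deffp} is often stated in integrated form, from every $t'$ in a set of full measure to every $t>t'$. The solution above satisfies this form too. Take $t'$ to be a Lebesgue point of both $\|\bfu_1\|^2$ and $\|\bfu_2\|^2$, and use the lower semicontinuity of these functions at $t$.
\end{rmk}

\end{document}
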